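\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Change of variables for one-dimensional Riesz gases:\\ bulk universality and crystallization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $n$ particles on the line with the long-range interaction $|x|^{-s}/s$, $-1<s<1$, $s\neq0$, in a general potential and at any inverse temperature $\beta$. One step uses a change of variables related to that of Shcherbina, which treats the logarithmic case $s=0$. For $0<s<1$ we prove that the local statistics at a fixed bulk point $\lambda_0$ converge, at a polynomial rate, to a translation invariant process. It depends only on $s$ and $\beta\rho^s(\lambda_0)$, where $\rho$ is the equilibrium density. For $-1<s<0$ we prove universality up to a translation. In this range the limit is a lattice with stationary displacements, and translation symmetry is broken at every temperature.
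\end{abstract}

\section{Introduction and main results}

Fix $\beta>0$ and $s\in(-1,1)\setminus\{0\}$. The Riesz gas is the distribution on $\R^n$ with the density
\begin{align}\label{p_n}
p_{n,\beta}(\bar\lambda)&=Z_n^{-1}e^{-\beta n^{-s}H(\bar\lambda)},\\
H(\bar\lambda)&=\sum_{i<j}g(\lambda_i-\lambda_j)+n\sum_{i}V(\lambda_i),\qquad g(x)=\frac{|x|^{-s}}{s}.\notag
\end{align}
Its expectation is denoted by $\langle\cdot\rangle_{V,n}$. The factor $n^{-s}$ makes the interaction of neighbouring particles of order one. The formal limit $s\to0$ gives $g=-\log|x|$, that is, the $\beta$-models of random matrix theory.

The equilibrium density is the probability density $\rho$, with support $\sigma$, for which
\begin{equation}\label{v}
v:=g*\rho+V-\mathrm{const}\ \ge0\ \text{ on }\R,\qquad v=0\ \text{ on }\sigma .
\end{equation}
We make two assumptions.

\smallskip
\noindent\textbf{C1.} $V\in C^2(\R)$, $\liminf_{|\lambda|\to\infty}V(\lambda)/|\lambda|>0$, and (\ref{v}) holds with a bounded, compactly supported $\rho$.

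\noindent\textbf{C2.} $\rho$ is positive and $C^1$ in a neighbourhood of the point $\lambda_0$.
\smallskip

\noindent There is no condition on the number of intervals of $\sigma$. The basic example is $V=\lambda^2$, where $\rho$ is proportional to $(a^2-\lambda^2)_+^{(1+s)/2}$ (see \cite{Ag}).

Local statistics are described in terms of
\begin{equation}\label{x}
x_i=n\rho(\lambda_0)(\lambda_i-\lambda_0),\qquad b=\beta\rho^s(\lambda_0).
\end{equation}
A \emph{local observable} is a function
\begin{equation}\label{Phi}
\Phi(\bar x)=F\Big(\sum_if_1(x_i),\dots,\sum_if_k(x_i)\Big),
\end{equation}
where the $f_l$ are Lipschitz with compact supports, and $F\in C^1(\R^k)$ has a polynomially bounded gradient. These observables determine the correlation functions and the law of the point process $\{x_i\}$. The bulk universality problem asks whether $\langle\Phi\rangle_{V,n}$ has a limit, and whether the limit depends on $\beta,V,\lambda_0$ only through $b$.

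For $s=0$ the answer is well known. The limit is the $\mathrm{Sine}_\beta$ process \cite{VV}. Its universality for all $\beta$ was proved by comparing conditioned measures \cite{BEY,EY}, by a change of variables \cite{Sh}, and by approximate transport maps \cite{BFG}. For rational $\beta$ it also follows from the loop equations \cite{BH}.

For $0<s<1$ no solvable model is available. Lebl\'e and Serfaty \cite{LS} showed that macroscopic averages of the local process concentrate on the minimizers of a free energy. For the gas on a circle with no potential, Dereudre and Vasseur \cite{DV} studied the limit points, and Boursier \cite{Bo1,Bo2} proved optimal rigidity, a central limit theorem and convergence of the local process. For general $V$, Peilen and Serfaty \cite{PS} obtained local laws down to the microscopic scale, and hence limits along subsequences. To our knowledge, convergence and universality have remained open, even for $V=\lambda^2$.

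For $-1<s<0$ even the qualitative behaviour has been unclear. The Coulomb gas, $s=-1$, breaks translation symmetry at all temperatures \cite{Ku,AM} (see \cite{DD} for $-2<s\le-1$), while $\mathrm{Sine}_\beta$ is translation invariant. The phase diagram between these two cases is among the open questions in Lewin's survey \cite{Le}. Simulations of Lelotte \cite{Lel} suggested a solid at low temperature and a fluid at high temperature.

This paper treats both ranges. One step of our argument is related to the idea of \cite{Sh}. There the variables are changed by the solution of
\begin{equation}\label{zeta}
\zeta'(\lambda)\,\rho(\zeta(\lambda))=\rho_1(\lambda)
\end{equation}
with a reference density $\rho_1$. The mean field terms then cancel, and what remains of the new interaction is a quadratic form in the fluctuations. For $s\ne0$ this form has the kernel $g(\zeta(\lambda)-\zeta(\mu))-g(\lambda-\mu)$. It is as singular as $g$ and changes the local temperature, so the Gaussian linearization of \cite{Sh} does not apply. We change variables in two other ways.

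First, we take $\rho_1$ close to $\rho$, and estimate the extra terms directly. A displacement by $t$ spacings of a block of $\ell$ particles costs about $t^2\ell^{-s}$. For $s>0$ this lets us replace a fixed $\lambda_0$ by an average over $\lambda_0$. For $s<0$ it pins the particles to a lattice.

Second, we match the conditional one-particle densities of two different gases, one particle after another. This couples their configurations $\bar x$ and $\bar y$. We then change variables in both gases at once:
\begin{equation}\label{swap}
x_i\to x_i-\phi(x_i)+\phi(y_i),\qquad y_i\to y_i-\phi(y_i)+\phi(x_i).
\end{equation}
The product of the two Jacobians is almost bounded below by one, and by convexity the total energy drops unless $\bar x$ and $\bar y$ are close on the support of $\phi'$. Hence they are close there.

Several ingredients come from elsewhere. The coupling is Knothe's map \cite{Kn}. Convexity along a transport was used for uniqueness of the log-gas in \cite{EHL}. Conditioning on distant particles is from \cite{BEY}, and nonlocal regularity estimates were used for local statistics in \cite{EY,Bo2}. The use of two opposite deformations is the Mermin--Wagner argument in the form of \cite{FP}. Our a priori bound moves one particle and applies potential theory, as is done for Coulomb gases in \cite{Am,Th}. The phase which detects symmetry breaking is that of \cite{AM,AGL}.

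Apart from textbook facts, the proofs use only the following formulas. They are classical for $0<s<1$ (see \cite{La,CS}), and extend to $s<0$ by analyticity in $s$.

\begin{proposition}\label{p:R}
Let $P_\tau(x)=\mathrm{const}\cdot\tau^{1-s}(x^2+\tau^2)^{s/2-1}$, $\tau>0$, be normalized to have integral one, and let
\[
\mathcal L_su(x)=\int_0^\infty\big(2u(x)-u(x+t)-u(x-t)\big)t^{s-2}dt .
\]
Then, with $c_s=(2\pi)^{-1}s(1-s)\cot(\pi s/2)>0$,
\begin{equation}\label{Riesz}
g*P_\tau=s^{-1}(x^2+\tau^2)^{-s/2},\qquad \varphi=c_s\mathcal L_s(g*\varphi),
\end{equation}
where $\varphi\in C_c^\infty(\R)$ or $\varphi=P_\tau$.
\end{proposition}

Our first result is bulk universality for $s>0$.

\begin{theorem}\label{t:1}
Let $0<s<1$. For every $b>0$ there is a translation invariant point process $\mathcal R_{s,b}$ of intensity one with the following property. If C1 and C2 hold and $\beta\rho^s(\lambda_0)=b$, then for every local observable
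\[
\big|\langle\Phi\rangle_{V,n}-\E\,\Phi(\mathcal R_{s,b})\big|\le Cn^{-c},
\]
where $c>0$ depends only on $s$. In particular, $\{x_i\}$ converges in law to $\mathcal R_{s,b}$.
\end{theorem}

For $s<0$ we order the particles, $x_1<\dots<x_n$, and take any integers $i_n$ for which
\begin{equation}\label{gamma}
\gamma_n:=i_n-\frac12-n\int_{-\infty}^{\lambda_0}\rho
\end{equation}
stays bounded.

\begin{theorem}\label{t:2}
Let $-1<s<0$. For every $b>0$ there is a stationary sequence $(X_j)_{j\in\mathbb Z}$, whose law depends only on $s$ and $b$, with the following properties.

(i) All moments of $X_0$ are finite, and $k^{-1}\sum_{j=1}^kX_j\to0$ almost surely. The law of the point process $\mathcal C_{s,b}=\{j+X_j\}$ is invariant under integer translations, and the laws of $\mathcal C_{s,b}+t$, $0\le t<1$, are mutually singular.

(ii) If C1 and C2 hold and $\beta\rho^s(\lambda_0)=b$, then there are random variables $h_n$ such that, in the sense of finite dimensional distributions,
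\[
(x_{i_n+j}-\gamma_n+h_n)_{j\in\mathbb Z}\longrightarrow(j+X_j)_{j\in\mathbb Z}.
\]
In particular, the gaps with fixed labels have a universal joint limit.

(iii) Assume also that $\sigma$ is an interval, that $\rho$ is positive and $C^1$ in its interior, and that $v>0$ outside $\sigma$. Then (ii) holds with $h_n=0$. The process $\{x_i\}$ converges along a subsequence if and only if $\gamma_n$ converges modulo $1$ along it. If $\gamma_n\to t$ modulo $1$, the limit is $\mathcal C_{s,b}+t$.
\end{theorem}

\textbf{Remarks}:

(i) Under the assumptions of Theorem \ref{t:2}(iii) the full sequence never converges, because $0<\int_{-\infty}^{\lambda_0}\rho<1$. So universality at a fixed point, which holds for $0\le s<1$, fails for $-1<s<0$ at every temperature.

(ii) The proofs also cover the jellium with unit background on $[-n/2,n/2]$ and walls at $\pm(n/2+1)$. For $s>0$ it converges to $\mathcal R_{s,b}$. For $s<0$ it converges to $\mathcal C_{s,b}$ along odd $n$ and to $\mathcal C_{s,b}+\frac12$ along even $n$. Thus there is no melting at high temperature.

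(iii) By crystallization we mean Theorem \ref{t:2}(i). We do not prove that the one-point density of $\mathcal C_{s,b}$ is nonconstant. We expect $\mathcal R_{s,b}$ to be the circular limit of \cite{Bo2}, but do not treat the circle here.

\smallskip
Section 2 derives Theorem \ref{t:1} from Lemmas \ref{l:1}--\ref{l:4}, which are proved in Section 3. Section 4 contains the proof of Theorem \ref{t:2}.

\section{Proof of Theorem \ref{t:1}}

The four lemmas of this section hold for both signs of $s$. We write $s_\pm=\max(\pm s,0)$ and assume that $n$ is large. The letters $C,c$ denote positive constants independent of $n$, and $\omega$ denotes a quantity $C\log^Cn$. All three may change from line to line. An event is \emph{overwhelming} if its complement has probability at most $Ce^{-c\log^2n}$.

In the variables (\ref{x}) the density $p(\bar x)$ is proportional to $e^{-b\mathcal H}$, where
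\begin{equation}\label{H}
\mathcal H(\bar x)=\sum_{i<j}g(x_i-x_j)+\sum_iQ(x_i),\qquad Q=q-g*\varrho,
\end{equation}
with $\varrho(x)=\rho(\lambda)/\rho(\lambda_0)$ and $q(x)=n^{1-s}\rho^{-s}(\lambda_0)v(\lambda)$. Globally,
\begin{equation}\label{G1}
\begin{gathered}
0\le\varrho\le C,\qquad \textstyle\int\varrho=n,\qquad \operatorname{supp}\varrho\subset[-Cn,Cn],\qquad q\ge0,\\
q(x)\le C\ \text{ if }\operatorname{dist}(x,\operatorname{supp}\varrho)\le1,\qquad q(x)\ge cn^{-s}|x|\ \text{ if }|x|\ge Cn.
\end{gathered}
\end{equation}
Moreover $\varrho(0)=1$, and on some interval $[-c_0n,c_0n]$
\begin{equation}\label{G2}
q=0,\quad \varrho\ge c,\quad|\varrho'|\le C/n,\quad|Q'|\le Cn^{-s},\quad|Q''|\le Cn^{-1-s}.
\end{equation}
The upper bound on $q$ holds because $v\le C\operatorname{dist}^{1-s}(\cdot,\sigma)$ near $\sigma$. Indeed, for $s>0$ the function $g*\rho$ is H\"older of order $1-s$. For $s<0$ its derivative is H\"older of order $-s$, and $v'=0$ on $\sigma$.

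We call any distribution satisfying (\ref{H})--(\ref{G2}) a \emph{gas}. The jellium of Remark (ii) is a gas for every $b$, with $q=0$ between the walls and $q=\infty$ outside.

Fix an even smooth probability density $\chi$ supported in $[-\frac12,\frac12]$, and write $\tilde f=f*\chi$. The discrepancy and its potential are
\[
D(x)=\#\{i:x_i\le x\}-\int_{-\infty}^x\varrho,\qquad U(x)=\int g(x-t)\,dD(t).
\]

\begin{lemma}\label{l:1}
On an overwhelming event, for all $j$ and all $x,x'\in\R$,
\begin{align}
&q(x_j)+\sum_{i\ne j:\ |x_i-x_j|\le1}|x_i-x_j|^{-s_+}\le\omega,\label{a}\\
&|\tilde U(x)-\tilde U(x')|\le\omega+C|x-x'|^{s_-},\label{b}\\
&|D(x)-D(x')|\le\omega(1+|x-x'|)^{s_+}.\label{c}
\end{align}
\end{lemma}

We call such configurations \emph{regular}. By (\ref{a}), they have at most $\omega$ particles in each unit interval. By (\ref{c}), their gaps in $[-c_0n,c_0n]$ are at most $\omega$, and $|D|\le\omega$ if $s<0$.

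\subsection{Change of variables in one gas}

Let $1\le\ell\le Cn$. Take $\xi\in C^1$ with $|\xi|\le C$ and $|\xi'|\le C/\ell$, supported in a subinterval of $[-c_0n,c_0n]$ of length at most $C\ell$. For $|t|\le c\ell$ the map $\zeta_t(x)=x+t\xi(x)$ satisfies $\frac12\le\zeta_t'\le2$. Applying it to every coordinate gives
\begin{equation}\label{R}
\E R_t=1,\qquad R_t:=\frac{p(\zeta_t(\bar x))}{p(\bar x)}\prod_i\zeta_t'(x_i).
\end{equation}

\begin{lemma}\label{l:2}
For regular configurations
\begin{equation}\label{logR}
|\log R_t+tS|\le\omega t^2\ell^{-s},\qquad S:=b\,\frac{d}{dt}\mathcal H(\zeta_t(\bar x))\Big|_{t=0}-\sum_i\xi'(x_i).
\end{equation}
If $s<0$, then also
\begin{equation}\label{S}
\Big|S+b\int(\varrho\xi)'U\,dx\Big|\le\omega .
\end{equation}
\end{lemma}

For the rest of the paper we fix the scales
\[
M=[n^{1/4}],\qquad K=[n^\delta],\qquad\delta=\min(|s|,1+s)/30.
\]

Let $s>0$. Take $\ell=n$, $\xi=1$ on $[-c_0n/2,c_0n/2]$, and $|t|\le K$. By (\ref{logR}), $R_tR_{-t}\ge1-\omega K^2n^{-s}$ on an overwhelming event. Therefore
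\[
\sum_\pm\E(\sqrt{R_{\pm t}}-1)^2=4-2\E(\sqrt{R_t}+\sqrt{R_{-t}})\le4-4\E(R_tR_{-t})^{1/4}\le\omega K^2n^{-s}.
\]
So $\E|R_t-1|\le\omega Kn^{-s/2}$, which bounds the total variation distance between the laws of $\bar x$ and $\zeta_t(\bar x)$. We have $\Phi(\zeta_t(\bar x))=\Phi(\bar x+t)$. Also, $|\Phi(\bar x+t)|$ is at most $\omega$ for regular $\bar x$ and at most $n^C$ always. Hence
\begin{equation}\label{shift}
|\E\Phi(\bar x+t)-\E\Phi(\bar x)|\le\omega Kn^{-s/2},\qquad|t|\le K.
\end{equation}

\subsection{Change of variables in two gases}

Take a second gas with the same $s$ and $b$, with $n_*\in[n,2n]$ particles $y_j$ and Hamiltonian $\mathcal H_*$. In each gas we relabel the particles in increasing order by consecutive integers. If $s>0$, the first particle in $[-3K,\infty)$ gets the label $-3K$. If $s<0$, the particle number $i_n$ of (\ref{gamma}) gets the label $0$.

Particles with $|j|<2K$ are called \emph{free}, and the others \emph{frozen}. The labelling involves only frozen particles. So, given the frozen particles, the free ones have density proportional to $e^{-b\mathcal H}$ on the simplex $x_{-2K}<x_{-2K+1}<\dots<x_{2K}$.

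Let $\Omega$ be the event that both configurations are regular. Since $\int_0^x\varrho=x+O(x^2/n)$, (\ref{c}) shows that on $\Omega$
\begin{equation}\label{rig}
|x_j-j|+|y_j-j|\le\omega(K+|j|)^{s_+},\qquad|j|\le M.
\end{equation}
If $s<0$, we allow each gas, together with its potential, to be translated by a function of its frozen particles which is bounded by $\omega$ on $\Omega$. This preserves (\ref{rig}).

Let $\alpha:\R\to[0,\frac14]$ be piecewise continuous and vanish outside $[-3K/2,3K/2]$. Let $\phi$ be a primitive of $\alpha$, and set
\begin{gather*}
u_j=x_j-y_j,\qquad z_j=\phi(x_j)-\phi(y_j),\qquad \Delta=\sum_{|j|<2K}\Big(\sqrt{\alpha(x_j)}-\sqrt{\alpha(y_j)}\Big)^2,\\
\Gamma=\mathcal H(\bar x)+\mathcal H_*(\bar y)-\mathcal H(\bar x-\bar z)-\mathcal H_*(\bar y+\bar z).
\end{gather*}
Thus $\Gamma$ is the energy released by (\ref{swap}). Only free particles are moved. On $\Omega$ the formula for $z_j$ gives $0$ for frozen labels.

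\begin{lemma}\label{l:3}
There is a coupling of the two gases such that
\begin{equation}\label{main}
\E\,\mathbf 1_\Omega\exp\{b\Gamma/2-2\Delta\}\le1 .
\end{equation}
\end{lemma}

For a pair $-M\le i<j\le M$ put $d=x_j-x_i$ and $d_*=y_j-y_i$. Let $A$ and $A_*$ be the means of $\alpha$ over $[x_i,x_j]$ and $[y_i,y_j]$. Then $w:=z_j-z_i=Ad-A_*d_*$. The distances after (\ref{swap}) are
\[
\hat d=d-w\ge\tfrac34d,\qquad\hat d_*=d_*+w\ge\tfrac34d_* .
\]
Let $a_{ij}$ be the mean of $g''(x)=(1+s)x^{-2-s}$ over the segment between $\hat d$ and $\hat d_*$.

\begin{lemma}\label{l:4}
On $\Omega$,
\begin{equation}\label{Gam}
\Gamma\ge\sum_{-M\le i<j\le M}G_{ij}-K^{-1},\qquad G_{ij}:=a_{ij}\,w\,(u_j-u_i-2w),
\end{equation}
and
\begin{equation}\label{Gij}
G_{ij}\ge-C\min(\hat d,\hat d_*)^{-s}\big(\sqrt A-\sqrt{A_*}\big)^2 .
\end{equation}
\end{lemma}

Suppose that $\sqrt\alpha$ has Lipschitz constant $l$ on an interval containing $x_i,x_j,y_i,y_j$. Then the triangle inequality in $L_2[0,1]$ gives
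\begin{equation}\label{Lip}
\big|\sqrt A-\sqrt{A_*}\big|\le l\max(|u_i|,|u_j|).
\end{equation}

\subsection{Comparison of the local statistics}

Let $s>0$. Choose $\alpha=\frac14$ on $[-K,K]$, such that $\sqrt\alpha$ has Lipschitz constant $C/K$. We estimate the terms of (\ref{main}) on $\Omega$, using (\ref{rig}). First, $\Delta\le\omega K^{2s-1}\le\omega K^s$.

If $|i|,|j|\le3K$, then (\ref{Gij}) and (\ref{Lip}) give $G_{ij}\ge-\omega K^{2s-2}(d^{-s}+d_*^{-s})$. By (\ref{a}), the sum of $d^{-s}+d_*^{-s}$ over these pairs is at most $\omega K^{2-s}$. So the negative parts of these $G_{ij}$ sum to at most $\omega K^s$.

If one label of the pair has modulus $k>3K$, then $G_{ij}=0$ unless the other label is free. In that case $|G_{ij}|\le\omega k^{-2-s}K^sk^s$. These terms also sum to at most $\omega K^s$.

Finally, if $j=i+1$ and $|i|\le3K/4$, then $A=A_*=\frac14$ and $a_{ij}\ge1/\omega$. Hence $G_{i,i+1}\ge(u_{i+1}-u_i)^2/\omega$.

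By (\ref{main}) and the Chebyshev inequality, $b\Gamma/2-2\Delta\le\log^2n$ on an overwhelming subset of $\Omega$. On this subset
\begin{equation}\label{gaps}
\sum_{|i|\le3K/4}(u_{i+1}-u_i)^2\le\omega K^s .
\end{equation}

Now we pass from gaps to observables. By (\ref{rig}),
\[
\int_{-K/2}^{K/2}\Phi(\bar x-t)\,dt=\sum_{|i|\le K/2}\int_0^{x_{i+1}-x_i}\Phi(\bar x-x_i-t)\,dt+O(\omega K^s),
\]
and the same holds for $\bar y$. In both gases the $i$th term involves only labels with $|j-i|\le\omega$. So the two $i$th terms differ by at most $\omega\sum_{|j-i|\le\omega}|u_{j+1}-u_j|$. By (\ref{gaps}) and the Schwarz inequality, the two integrals differ by at most $\omega K^{(1+s)/2}$. We divide by $K$, take expectations, and use (\ref{shift}) for both gases:
\begin{equation}\label{Cauchy}
|\E\Phi(\bar x)-\E\Phi(\bar y)|\le\omega\big(K^{(s-1)/2}+Kn^{-s/2}\big)\le Cn^{-c(s)}.
\end{equation}

Apply (\ref{Cauchy}) to one model with $n$ and $n_*\in[n,2n]$ particles, and sum over the scales $2^kn$. This shows that $\E\Phi$ converges at the rate $n^{-c(s)}$. Applied to two models with $n_*=n$, (\ref{Cauchy}) shows that the limit depends only on $s$, $b$ and $\Phi$.

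The choice $F(t)=t$ gives tightness of the point processes. The choices $F=\cos,\sin$ give convergence of their characteristic functionals. Hence they converge in law to some $\mathcal R_{s,b}$. Since $\Phi^2$ is also a local observable, $\Phi$ is uniformly integrable, and $\lim\E\Phi=\E\Phi(\mathcal R_{s,b})$. The limit is translation invariant by (\ref{shift}). Averaging (\ref{shift}) over $t$ with $\Phi=\sum f(x_i)$ and using (\ref{c}), we find that its intensity is one. \hfill$\square$

\section{Proofs of the auxiliary results}

\textit{Proof of Lemma \ref{l:1}.}
We use the following maximum principle. If $\varphi\in C_c^\infty$ and $\int\varphi>0$, then $g*\varphi\sim g\int\varphi$ at infinity, so $g*\varphi$ attains its maximum. By (\ref{Riesz}), $\varphi>0$ at that point. Likewise, if $\int\varphi<0$, the minimum is attained at a point where $\varphi<0$.

In this proof the particles are not ordered. Put $U_j=U-g(\cdot-x_j)$. Given the other particles, $x_j$ has density $Z_j^{-1}e^{-b(U_j+q)}$. By (\ref{G1}), $\int e^{-bq/2}\le Cn$. So the probability that this density, evaluated at $x_j$, is below $e^{-\log^2n-bq(x_j)/2}$ is at most $Cne^{-\log^2n}$. Thus on an overwhelming event
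\[
U_j(x_j)+q(x_j)/2\le b^{-1}(\log^2n-\log Z_j)\qquad\text{for all }j.
\]
The function $\tilde U_j$ is the potential of a density of total mass $-1$. So it attains its minimum at a point $x^*$ within distance $\frac12$ of $\operatorname{supp}\varrho$. The Jensen inequality for the density $\chi(\cdot-x^*)$ and (\ref{G1}) give $\log Z_j\ge-b\tilde U_j(x^*)-C$. Therefore
\begin{equation}\label{min}
U_j(x_j)+q(x_j)/2\le\min\tilde U_j+\omega\qquad\text{for all }j.
\end{equation}
The rest of the proof is deterministic.

Let $g_\tau=g*P_\tau$. By (\ref{Riesz}), for $\tau\ge1$
\[
g(x)-g_\tau(x)=\int_0^\tau\frac{t\,dt}{(x^2+t^2)^{1+s/2}}\ge\frac{\tau^2/2}{(x^2+\tau^2)^{1+s/2}},\qquad
|\tilde g_\tau-g_\tau|(x)\le\frac{C}{(x^2+\tau^2)^{1+s/2}},
\]
where $C$ does not depend on $\tau$. Fix $\tau$ so large that $f:=g-\tilde g_\tau\ge(g-g_\tau)/2$. Then $f$ is positive and integrable, and $f(x)\ge c|x|^{-s_+}$ for $|x|\le1$. Since
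\[
\min\tilde U_j\le(\tilde U_j*P_\tau)(x_j)=U_j(x_j)-\sum_{i\ne j}f(x_j-x_i)+(f*\varrho)(x_j),
\]
(\ref{min}) implies (\ref{a}).

The functions $\tilde g''$ and $\tilde g-g$ are $O(|x|^{-2-s})$ at infinity. So (\ref{a}) bounds $|\tilde U''|$, $|\tilde U_j''|$ and $|\tilde U_j(x_j)-U_j(x_j)|$ by $\omega$. By (\ref{min}), the nonnegative function $\tilde U_j-\min\tilde U_j$ is then at most $\omega$ at $x_j$. Its second derivative is bounded by $\omega$, hence so is its first derivative at $x_j$, and
\begin{equation}\label{near}
\tilde U_j(t)\le\min\tilde U_j+\omega,\qquad|t-x_j|\le1.
\end{equation}
Fix $x$, and let $t^*$ be a maximum point of $t\mapsto\tilde U(t)+\tilde g(t-x)$. It lies within distance $\frac12$ of some $x_j$ or of $x$. In the first case (\ref{near}) and the boundedness of $\tilde g'$ give
\[
\tilde U(t^*)+\tilde g(t^*-x)\le\tilde U_j(x)+\tilde g(x_j-x)+\omega=\tilde U(x)+\omega.
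\]
In the second case $\tilde U'(t^*)=-\tilde g'(t^*-x)$ is bounded and $|\tilde U''|\le\omega$, so the maximum is again at most $\tilde U(x)+\omega$. Thus $\tilde U(t)-\tilde U(x)\le\omega-\tilde g(t-x)$ for all $t$ and $x$, which proves (\ref{b}). It follows also that $|\tilde U'|\le\omega$.

Since $dD$ has total mass zero, $\tilde U(t)=O(|t|^{-1-s})$ and $\tilde U'(t)=O(|t|^{-2-s})$ at infinity, for each fixed configuration. We have
\begin{equation}\label{D}
\tilde D(x)=\frac{c_s}{1-s}\int_0^\infty\big(\tilde U(x-t)-\tilde U(x+t)\big)t^{s-1}dt.
\end{equation}
Indeed, both sides vanish at $-\infty$, and their derivatives agree by (\ref{Riesz}) after an integration by parts in $t$. Let $D^{<r}$ and $D^{>r}$ be the contributions of $t<r$ and $t>r$. From (\ref{b}), the bound on $\tilde U'$, and the same integration by parts,
\begin{equation}\label{Dr}
|D^{<r}|\le\omega r^{s_+},\qquad|(D^{>r})'|\le\omega r^{s_+-1},\qquad1\le r\le Cn.
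\end{equation}
By (\ref{a}), $|D-\tilde D|\le\omega$, and $D$ vanishes outside $[-Cn,Cn]$. Taking $r=1+|x-x'|$ we obtain (\ref{c}). \hfill$\square$

\medskip
\textit{Proof of Lemma \ref{l:2}.}
We have $\log R_0=0$ and $\partial_t\log R_t|_{t=0}=-S$. Since $\frac12\le\zeta_t'\le2$, (\ref{G2}) and (\ref{a}) give
\[
|\partial_t^2\log R_t|\le C\sum_{i:\,x_i\in\operatorname{supp}\xi}\Big(\sum_{j\ne i}\frac{|x_i-x_j|^{-s}}{\ell^2+|x_i-x_j|^2}+n^{-1-s}+\ell^{-2}\Big)\le\omega\ell^{-s}.
\]
This proves (\ref{logR}).

Let $s<0$, and put $\psi=\varrho\xi$ and $\mathcal K(x,x')=g'(x-x')(\xi(x)-\xi(x'))$. This kernel is symmetric and continuous, and it vanishes on the diagonal. As $Q'=-g'*\varrho$ on the support of $\xi$,
\[
\int\mathcal K(x,x')\varrho(x')dx'=-(\xi Q'+g*\psi')(x),\qquad\frac12\iint\mathcal K\varrho\varrho=-\int(g*\psi')\varrho .
\]
Substitute $\sum\delta_{x_i}=\varrho\,dx+dD$ in $\frac12\sum_{i,j}\mathcal K(x_i,x_j)+\sum_i(\xi Q')(x_i)$. The mean field terms cancel, as in \cite{Sh}, and we get
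\[
\frac{d}{dt}\mathcal H(\zeta_t(\bar x))\Big|_{t=0}=-\int\psi'U\,dx+\frac12\iint\mathcal K(x,x')\,dD(x)\,dD(x').
\]
Write $\mathcal K=\mathcal K_1+\mathcal K_2$ according to $g=\tilde g+(g-\tilde g)$. Both kernels vanish unless $x$ or $x'$ belongs to the support of $\xi$, and
\[
|\partial_x\partial_{x'}\mathcal K_1|+|\mathcal K_2|\le C\ell^{-1}(1+|x-x'|)^{-2-s}.
\]
For $\mathcal K_1$ we integrate by parts in both variables and use $|D|\le\omega$. For $\mathcal K_2$ we use that $|dD|$ gives mass at most $\omega$ to unit intervals. So the double integral is at most $\omega$ in modulus. Since also $\sum|\xi'(x_i)|\le\omega$, (\ref{S}) follows. \hfill$\square$

\medskip
\textit{Proof of Lemma \ref{l:3}.}
Sample the frozen particles of the two gases independently, and perform the translations, if any. Suppose that $x_{2K},y_{2K}\in(3K/2,3K)$ and $x_{-2K},y_{-2K}\in(-3K,-3K/2)$, and that the translations are at most $K$. Otherwise $\Omega$ cannot occur, and we couple the free particles arbitrarily.

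The conditional densities of the free particles are bounded, positive and continuous on their open simplices. Let $p_i$ and $p_{*i}$ be the densities of the $i$th particles, given the frozen particles and the free particles with smaller labels. Define successively $y_i=T_i(x_i)$, where $T_i$ is the increasing bijection of $(x_{i-1},x_{2K})$ onto $(y_{i-1},y_{2K})$ solving
\[
T_i'(x)\,p_{*i}(T_i(x))=p_i(x).
\]
This defines a coupling. Put $\tau_i=T_i'(x_i)>0$.

The quantity $x_i-z_i=(x_i-\phi(x_i))+\phi(y_i)$ is the sum of an increasing function of $x_i$ and a nondecreasing function of $y_i$. Also $z_{\pm2K}=0$. Hence $\bar x\mapsto\bar x-\bar z$ maps the simplex into itself. Its $i$th coordinate depends only on $x_k$, $k\le i$, and has derivative $1-\alpha(x_i)+\alpha(y_i)\tau_i>0$ in $x_i$. Changing the variables one at a time, starting from the last, we find for the conditional expectation
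\[
\E\,e^{b(\mathcal H(\bar x)-\mathcal H(\bar x-\bar z))}\prod_i\big(1-\alpha(x_i)+\alpha(y_i)\tau_i\big)\le1.
\]
The construction is symmetric in the two gases, so
\[
\E\,e^{b(\mathcal H_*(\bar y)-\mathcal H_*(\bar y+\bar z))}\prod_i\big(1-\alpha(y_i)+\alpha(x_i)/\tau_i\big)\le1.
\]
For $\mu,\nu\in[0,\frac14]$ and $\tau>0$,
\begin{align*}
\sqrt{(1-\mu+\nu\tau)(1-\nu+\mu/\tau)}&\ge\sqrt{(1-\mu)(1-\nu)}+\sqrt{\mu\nu}\\
&\ge1-(\sqrt\mu-\sqrt\nu)^2\ge e^{-2(\sqrt\mu-\sqrt\nu)^2}.
\end{align*}
The Schwarz inequality now gives (\ref{main}). \hfill$\square$

\medskip
\textit{Proof of Lemma \ref{l:4}.}
Let $Q_M=Q+\sum_{|j|>M}g(\cdot-x_j)$. We claim that $|Q_M'|\le K^{-4}$ on $[-3K,3K]$, in the coordinates before translation. For $s>0$, (\ref{G2}), (\ref{a}) and (\ref{rig}) give $|Q_M'|\le\omega M^{-s}$. For $s<0$,
\[
Q_M'(x)=\int_{|t|>M}g'(x-t)\,dD(t)-\int_{|t|\le M}g'(x-t)\varrho(t)\,dt+O(\omega M^{-1-s}).
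\]
The first integral is $O(\omega M^{-1-s})$ by an integration by parts. The second is $O(KM^{-1-s}+M^{1-s}/n)$, because $g'$ is odd and $\varrho=1+O(M/n)$. The claim follows from the choice of $K$ and $M$. It holds for the second gas too. Since $|z_i|\le K$, these external fields contribute at most $K^{-1}$ to $|\Gamma|$.

For the remaining pairs, convexity of $g$ on $(0,\infty)$ gives
\[
g(d)+g(d_*)-g(\hat d)-g(\hat d_*)\ge w\big(g'(\hat d)-g'(\hat d_*)\big)=a_{ij}w(\hat d-\hat d_*)=G_{ij}.
\]
This proves (\ref{Gam}). With $B=1-2A$ and $B_*=1-2A_*$,
\begin{align*}
w(\hat d-\hat d_*)&=(Ad-A_*d_*)(Bd-B_*d_*)\\
&=\big(\sqrt{AB}\,d-\sqrt{A_*B_*}\,d_*\big)^2-dd_*\big(\sqrt{AB_*}-\sqrt{A_*B}\big)^2\\
&\ge-C\hat d\hat d_*\big(\sqrt A-\sqrt{A_*}\big)^2.
\end{align*}
Finally, $1-t^{1+s}\le2(1-t)$ on $[0,1]$, which yields $a_{ij}\hat d\hat d_*\le2\min(\hat d,\hat d_*)^{-s}$. This proves (\ref{Gij}). \hfill$\square$

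\section{Proof of Theorem \ref{t:2}}

Now $s<0$. We use the labels of Subsection 2.2, so $x_j$ denotes the particle number $i_n+j$. The first step improves (\ref{rig}) for averages.

\begin{lemma}\label{l:5}
There is a random variable $h_n$, independent of the choice of $i_n$, such that on an overwhelming event
\begin{equation}\label{sums}
\Big|\sum_{j\in J}(x_j-j-\gamma_n+h_n)\Big|\le\omega|J|^{1+s/2}
\end{equation}
for all intervals of integers $J\subset[-M,M]$. Under the assumptions of Theorem \ref{t:2}(iii), and for the jellium, $h_n\to0$ in probability.
\end{lemma}

\textit{Proof.}
Let $\chi_\ell=\ell^{-1}\chi(\cdot/\ell)$. Take a dyadic $\ell\ge1$, $\ell'\in\{\ell,2\ell\}$, and integers $k,k'$ with $|k-k'|\le2\ell$, all bounded by a small multiple of $n$. Let $\psi$ be the compactly supported primitive of $\chi_\ell(\cdot-k)-\chi_{\ell'}(\cdot-k')$, and put $\xi=\psi/\varrho$. Then $\zeta_t$ solves $\zeta'\varrho(\zeta)=\varrho+t\psi'$ to first order in $t$.

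Take $t=c\ell^{s/2}$. By (\ref{R}), $R_{\pm t}\le e^{\log^2n}$ for all these choices on one overwhelming event. There Lemma \ref{l:2} gives $|S|\le\omega\ell^{-s/2}$, and hence
\[
|(U*\chi_\ell)(k)-(U*\chi_{\ell'})(k')|\le\omega\ell^{-s/2}.
\]
We sum over the dyadic scales, and use (\ref{b}) to pass to non-integer points. With $r=c_1n$ and small $c_1$ this gives
\begin{equation}\label{Hol}
|\tilde U(x)-\tilde U(x')|\le\omega(1+|x-x'|)^{-s/2},\qquad|x|,|x'|\le2r.
\end{equation}

Put $h_n=D^{>r}(0)$. By (\ref{Dr}), $|h_n|\le\omega$, and $|D^{>r}-h_n|\le\omega M/n$ on $[-2M,2M]$. Let $[a,a+l]\subset[-2M,2M]$, $l\ge1$. Then
\[
\int_a^{a+l}\big(\tilde U(x-t)-\tilde U(x+t)\big)dx=\int_{-t}^t\big(\tilde U(a+x)-\tilde U(a+l+x)\big)dx.
\]
By (\ref{Hol}), this is $O(\omega tl^{-s/2})$ for $t\le l$, and $O(\omega lt^{-s/2})$ for $l\le t\le r$. We insert these bounds in (\ref{D}). Replacing $\tilde D$ by $D$ changes the integral over $[a,a+l]$ by at most $\omega$, so
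\begin{equation}\label{intD}
\Big|\int_a^{a+l}(D-h_n)\,dx\Big|\le\omega l^{1+s/2}.
\end{equation}
On the other hand, by (\ref{gamma}), for $|x|\le2M$
\[
D(x)=\sum_j\big(\mathbf 1_{x_j\le x}-\mathbf 1_{j+\gamma_n\le x}\big)+\tfrac12-\{x-\gamma_n\}+O(M^2/n),
\]
where $\{\cdot\}$ is the fractional part. As $|D|\le\omega$, only labels with $|j-x|\le\omega$ contribute. So for integers $a,l$ the integral of $D$ over $[a,a+l]$ equals $-\sum_{a\le j<a+l}(x_j-j-\gamma_n)+O(\omega)$. With (\ref{intD}) this proves (\ref{sums}).

For the last assertion, fix $\varepsilon>0$. By (\ref{a}), all particles lie within $\varepsilon n$ of the interval $\operatorname{supp}\varrho$. Apply the maximum principle to $\tilde U\pm t\tilde g$ and let $t\downarrow0$. This shows that the oscillation of $\tilde U$ on $\R$ equals its oscillation on the $2\varepsilon n$-neighbourhood of $\operatorname{supp}\varrho$. Inside the support, at distance at least $\varepsilon n/2$ from its ends, (\ref{G2}) holds with constants depending on $\varepsilon$. So the proof of (\ref{Hol}) applies around every point at distance at least $\varepsilon n$ from the ends. Near the ends we use (\ref{b}). Altogether, on an overwhelming event,
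\[
\operatorname{osc}_\R\tilde U\le C_\varepsilon\omega n^{-s/2}+C(\varepsilon n)^{-s},
\]
where $C$ does not depend on $\varepsilon$. By (\ref{D}), $|h_n|\le Cn^s\operatorname{osc}_\R\tilde U$. Hence $h_n\to0$ in probability. \hfill$\square$

\medskip
We return to the two gases of Subsection 2.2, and shrink $\Omega$ so that (\ref{sums}) holds for both. Put
\[
\eta=|s|/2,\qquad L=K^{\eta/2}.
\]
Translate the first gas by $-\theta$, where $\theta=K^{-1}\sum_{2K\le j<3K}(x_j-j)$, and the second gas in the same way. By (\ref{sums}),
\begin{equation}\label{theta}
|\theta-\gamma_n+h_n|\le\omega K^{-\eta}.
\end{equation}
After the translations, on $\Omega$, for $|j|\le M$ and intervals $J\subset[-M,M]$,
\begin{equation}\label{u}
|x_j-j|,\ |y_j-j|\le\omega_0,\qquad\Big|\sum_{j\in J}u_j\Big|\le\omega\big(|J|^{1+s/2}+|J|K^{s/2}\big),
\end{equation}
where $\omega_0$ is a fixed power of $\log n$.

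We will use Lemma \ref{l:3} with
\[
\alpha=m\mathbf 1_{[-K,K]},\qquad m(x)=(x^2+L^2)^{-\eta/2}.
\]
Introduce the notation
\begin{gather*}
r_i=(i^2+L^2)^{1/2},\qquad m_i=m(i),\qquad W_i=r_i^{-1-s-\eta},\qquad k_{ij}=|i-j|^{-2-s},\\
\epsilon_{ij}=k_{ij}\Big(r_i^{-1-\eta}+r_j^{-1-\eta}+\frac{|m_i-m_j|}{|i-j|}+(m_i-m_j)^2\Big).
\end{gather*}
The reason for this choice is that $m$ is strictly superharmonic for the kernel $k_{ij}$.

\begin{lemma}\label{l:6}
For all $i\in\mathbb Z$,
\begin{equation}\label{super}
\sum_{j\ne i}\epsilon_{ij}\le CL^{-\eta}W_i,\qquad\sum_{j\ne i}k_{ij}(m_i-m_j)\ge cW_i,\qquad\sum_{j\neq i}k_{ij}(m_i+m_j)\le Cm_i.
\end{equation}
\end{lemma}

\textit{Proof.}
For $|j-i|\le r_i/2$, the numbers $r_i$ and $r_j$ are comparable, and $|m_i-m_j|\le Cr_i^{-1-\eta}|i-j|$. These $j$ contribute at most $C(r_i^s+r_i^{-\eta})W_i$ to the first sum. For the other $j$ we have
\[
\sum_{|j-i|>r_i/2}k_{ij}(m_i+m_j)\le CW_i,
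\]
because $\sum_{|j|\le2r_i}m_j\le Cr_i^{1-\eta}$. Also $\epsilon_{ij}\le CL^{-\eta}k_{ij}(m_i+m_j)$ for these $j$. This gives the first and the third bounds.

Next, since $0<\eta<|s|$,
\[
m(x)=c\int_0^\infty(x^2+L^2+\tau)^{s/2}\,\tau^{(|s|-\eta)/2-1}d\tau .
\]
Proposition \ref{p:R}, with $-s$ in place of $s$, gives
\[
\mathcal L_{-s}(x^2+t^2)^{s/2}=c\,t^{1+s}(x^2+t^2)^{-1-s/2}>0.
\]
Keeping only $\tau\in[r_i^2,2r_i^2]$ in the integral, we obtain
\[
\int\frac{m_i-m(t)}{|i-t|^{2+s}}\,dt=\mathcal L_{-s}m(i)\ge cW_i .
\]
For $j\ne i$, the integral over $|t-j|\le\frac12$ differs from $k_{ij}(m_i-m_j)$ by at most $C\epsilon_{ij}$. The integral over $|t-i|\le\frac12$ is $O(r_i^sW_i)$. So the second bound follows from the first. \hfill$\square$

\medskip
We claim that on $\Omega$
\begin{equation}\label{key}
b\Gamma/2-2\Delta\ge c\sum_{|i|\le L}W_iu_i^2-\omega K^{-\eta}.
\end{equation}
Divide the labels in $[-M,M]$ into the inner set $I=\{|i|\le K-4\omega_0\}$, the outer set $O=\{K+4\omega_0\le|j|\le M\}$, and the remaining layer, which has at most $\omega$ elements. Write $z_i=\alpha_iu_i$, where $\alpha_i$ is the mean of $\alpha$ between $x_i$ and $y_i$. Then $\alpha_i=m_i+O(\omega r_i^{-1-\eta})$ on $I$, and $\alpha_j=0$ on $O$.

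Call a pair \emph{near} if $|i-j|\le6\omega_0$, and \emph{far} otherwise. For near pairs the factor $\min(\hat d,\hat d_*)^{-s}$ in (\ref{Gij}) is at most $\omega$. For far pairs, $\hat d$ and $\hat d_*$ differ from $|i-j|$ by at most $3\omega_0$, so
\begin{equation}\label{aij}
a_{ij}\le Ck_{ij},\qquad|a_{ij}-(1+s)k_{ij}|\le\omega k_{ij}/|i-j|.
\end{equation}
Pairs inside $O$ have $G_{ij}=0$. We consider the other pairs in three groups.

\emph{Pairs with a label in the layer.} For near pairs, (\ref{Gij}) gives $G_{ij}\ge-\omega K^{-\eta}$. For far pairs, $|G_{ij}|\le\omega k_{ij}(m_i+m_j)$. By (\ref{super}), this group contributes at least $-\omega K^{-\eta}$.

\emph{Pairs inside $I$.} We have $w=\frac12(\alpha_i+\alpha_j)(u_j-u_i)+\frac12(\alpha_j-\alpha_i)(u_i+u_j)$. Since $\alpha\le\frac14$, it follows that
\[
w(u_j-u_i-2w)\ge\tfrac12(\alpha_j-\alpha_i)(u_j^2-u_i^2)-2(\alpha_j-\alpha_i)^2(u_i^2+u_j^2).
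\]
For far pairs this and (\ref{aij}) give
\begin{equation}\label{in}
G_{ij}\ge\frac{1+s}2k_{ij}(m_j-m_i)(u_j^2-u_i^2)-\omega\epsilon_{ij}(u_i^2+u_j^2).
\end{equation}
For near pairs, (\ref{Gij}) and (\ref{Lip}) give $G_{ij}\ge-\omega r_i^{-2-\eta}(u_i^2+u_j^2)$, and $k_{ij}|m_j-m_i|\le\omega\epsilon_{ij}$. So (\ref{in}) holds for them too. The first terms in (\ref{in}) sum to
\[
\frac{1+s}2\sum_{i\in I}u_i^2\sum_{j\in I,\,j\ne i}k_{ij}(m_i-m_j).
\]
By (\ref{super}), the inner sum is at least $cW_i-m_i\sum_{j\notin I}k_{ij}$. The labels $j$ in the layer, and those with $|j|>M$, cost at most $\omega K^{-\eta}+\omega KM^{-1-s}\le\omega K^{-\eta}$ in total. The terms with $\epsilon_{ij}$ are absorbed by $cW_i$, because $\omega L^{-\eta}\to0$. With $\kappa_i=\sum_{j\in O}k_{ij}$, we obtain
\begin{equation}\label{II}
\sum_{i,j\in I,\ i<j}G_{ij}\ge\sum_{i\in I}\Big(cW_i-\frac{1+s}2m_i\kappa_i\Big)u_i^2-\omega K^{-\eta}.
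\end{equation}

\emph{Pairs with $i\in I$ and $j\in O$, in either order.} These pairs are far, and
\[
G_{ij}=a_{ij}\alpha_iu_i\big((1-2\alpha_i)u_i-u_j\big).
\]
Put $t_i=K-|i|$, so that $\kappa_i\ge ct_i^{-1-s}$. Summation by parts on each half of $O$ and (\ref{u}) give, for $F_i:=\sum_{j\in O}k_{ij}u_j$,
\[
|F_i|\le\omega\sum_{k\ge1}\frac{k^{1+s/2}+kK^{s/2}}{(t_i+k)^{3+s}}\le\omega t_i^{-1-s/2}.
\]
Thus $F_i^2/\kappa_i\le\omega/t_i$. Using (\ref{aij}) and $\alpha_i(1-2\alpha_i)=m_i(1+o(1))$, we get
\begin{align}
\sum_{j\in O}G_{ij}&=(1+s)\alpha_i\big((1-2\alpha_i)\kappa_iu_i^2-u_iF_i\big)+O(\omega m_it_i^{-2-s})\notag\\
&\ge\frac{1+s}2m_i\kappa_iu_i^2-\frac{\omega m_i}{t_i}.\label{IO}
\end{align}
The first term of (\ref{IO}) cancels the negative term of (\ref{II}), and $\sum_{i\in I}m_i/t_i\le\omega K^{-\eta}$. Finally,
\[
\Delta\le C\sum_{i\in I}r_i^{-2-\eta}u_i^2+\omega K^{-\eta},
\]
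where $r_i^{-2-\eta}\le W_i/L$. Together with (\ref{Gam}), these bounds prove (\ref{key}).

Insert (\ref{key}) in (\ref{main}) and use $e^t\ge1+t$. Since $\Omega$ is overwhelming and $W_i\ge c/L$ for $|i|\le L$,
\begin{equation}\label{fin}
\E\,\mathbf 1_\Omega\sum_{|i|\le L}u_i^2\le\omega LK^{-\eta}=\omega/L.
\end{equation}

Return to the coordinates before translation. For $|j|\le M$ set $X_j^{(n)}=x_j-j-\gamma_n+h_n$ on the event of Lemma \ref{l:5}, and $X_j^{(n)}=0$ off it. Define $X_{*j}^{(n_*)}$ in the same way for the second gas. These variables are bounded by $\omega$. So (\ref{fin}) and (\ref{theta}) give, for each fixed $p\ge2$,
\[
\E\sum_{|j|\le L}\big|X_j^{(n)}-X_{*j}^{(n_*)}\big|^p\le\omega/L .
\]
Here $L$ grows like a positive power of $n$. Summing over the scales $2^kn$, we see that the finite dimensional laws of $X^{(n)}$ are Cauchy in every Wasserstein metric. The limit $(X_j)$ therefore has all moments. Taking $n_*=n$ shows that it depends only on $s$ and $b$. This proves (ii).

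Replacing $i_n$ by $i_n+1$ shifts the sequence $X^{(n)}$ by one step and does not change the limit. So $(X_j)$ is stationary. The same summation shows that the laws of $(X^{(n)}_j)_{|j|\le L}$ and $(X_j)_{|j|\le L}$ are at quadratic Wasserstein distance at most $\omega L^{-1/2}$. By (\ref{sums}), the average of $X_1,\dots,X_{[L]}$ then tends to zero in probability. By the ergodic theorem, $k^{-1}\sum_{j=1}^kX_j\to0$ almost surely.

Stationarity makes the law of $\mathcal C_{s,b}$ invariant under integer translations. The sequence $j+X_j$ is nondecreasing by (ii), and it tends to $\pm\infty$ as $j\to\pm\infty$. For a configuration enumerated in increasing order as $(x_j)_{j\in\mathbb Z}$, consider
\[
\lim_{k\to\infty}\frac1k\sum_{j=1}^k(x_j-j)\pmod 1 .
\]
This quantity does not depend on where the enumeration starts, and it equals $t$ almost surely for $\mathcal C_{s,b}+t$. Hence these processes are mutually singular for $0\le t<1$, which completes (i).

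Under the assumptions of (iii), $h_n\to0$ by Lemma \ref{l:5}. Since the particles are ordered, (ii) then implies that $\{x_i\}$ converges in law to $\mathcal C_{s,b}+t$ along every subsequence on which $\gamma_n\to t$ modulo $1$. By (i), different values of $t$ modulo $1$ give different limits. This proves (iii). \hfill$\square$

\end{document}
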